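# Lower bounds for the number of scattering resonances in odd dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge3$ be odd and let $V\neq0$ be any real, bounded, compactly supported potential. We prove that the resonance counting function of $-\Delta+gV$ has the maximal order of growth $d$ for all couplings $g$ outside a set of Hausdorff dimension zero. The lower bound holds at all large radii and is optimal up to logarithms. The logarithms are absent if $V$ is even or of one sign. We also prove the optimal bound $cr^d$, with no exceptional parameters, for a class of non-radial potentials and, when $d\equiv3 \pmod 4$, for every smooth strictly star-shaped obstacle. In particular, every smooth convex obstacle in $\mathbb R^3$ has $\asymp r^3$ resonances of modulus at most $r$.

## 1. Introduction

Throughout, $d\ge 3$ is odd. The resonances of $-\Delta+V$, $V\in L^\infty_c(\mathbb R^d)$, are the poles of the continuation of $(-\Delta+V-k^2)^{-1}$ from $\operatorname{Im}k\gg1$ to $\mathbb C$. Let $n_V(r)$ count those with $|k|\le r$, with multiplicity, and put
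$$N_V(r)=\int_1^r n_V(t)\,\frac{dt}t .$$
An *obstacle* is a nonempty bounded open set $\mathcal O$ with smooth boundary and connected exterior. We define $n_{\mathcal O}(r)$ in the same way, using the exterior Dirichlet Laplacian.

Melrose [M1] and Zworski [Z1] proved that $n_{\mathcal O}(r)$ and $n_V(r)$ are $O(r^d)$. It is a long-standing problem to prove matching lower bounds for obstacles and for real $V\ne0$; see [Z4]. Complex potentials may have no resonances at all [C2].

### Previous results

* **General real potentials.** For smooth $V\neq0$, Sá Barreto [SB] proved $\limsup n_V(r)/r>0$. For bounded $V\neq0$, Smith and Zworski [SmZ] proved that there is at least one resonance, and infinitely many if $V\in H^{(d-3)/2}$.
* **Potentials of one sign**, bounded away from zero on a ball. Lax and Phillips [LP] and Vasy [Va] proved $n_V(r)\ge cr^{d-1}$. Christiansen [C1] proved $\limsup \log n_{gV}(r)/\log r=d$ for $g$ outside a polar set.
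* **Radial and generic potentials.** Zworski [Z2] proved $n_V(r)\sim cr^d$ for radial potentials that are $C^2$ on a ball and jump at its boundary. Maximal growth is generic, in various senses, by work of Christiansen and Hislop [CH], Dinh and Vu [DV] and Cunningham [Cu]. These arguments need a family that already contains a potential with maximal growth. They do not apply to the family $gV$ for a general sign-changing $V$.
* **Obstacles.** The general lower bound is $cr^{d-1}$ [LP, Be]. Sjöstrand and Zworski [SjZ] found asymptotics of order $r^{d-1}$ in bands for certain convex obstacles. The bound $cr^d$ is known for balls [St2] and under trapping assumptions [St1]. Its even-dimensional analogue is known for all obstacles [C3].

### New results

**Theorem 1.** *Let $V\in L^\infty_c(\mathbb R^d;\mathbb R)$, $V\ne0$. There are $c>0$ and a set $Z\subset\mathbb R$ of Hausdorff dimension zero such that the following hold for $g\in\mathbb R\setminus Z$ and all $r\ge r_0(g)$.*

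*(a) We have*
$$N_{gV}(r)\ge \frac{c\,r^d}{(\log r)^{d-1}},\qquad n_{gV}(r)\ge \frac{c\,r^d}{(\log r)^{d-1}\log\log r}.$$
*In particular, $\lim_{r\to\infty}\log n_{gV}(r)/\log r=d$.*

*(b) If $V$ has one sign, or if $V(-x)=V(x)$, then $n_{gV}(r)\ge cr^d$.*

Call a smooth bounded domain $\Omega$ *strictly star-shaped* if $x\cdot\nu>0$ on $\partial\Omega$, where $\nu$ is the outward normal. After a translation, every smooth bounded convex domain has this property.

**Theorem 2.** *Let $\Omega$ be strictly star-shaped and let $V=1_\Omega W$, where $W$ is real and Lipschitz on $\overline\Omega$. Assume that either*

*(i) $W>0$ on $\partial\Omega$, or*

*(ii) outside a compact subset of $\Omega$ we have $W>0$ in $\Omega$ and $x\cdot\nabla W\le-3W$ a.e.*

*Then $\liminf_{r\to\infty} n_{gV}(r)/r^d>0$ for every real $g\ne0$.*

Case (i) includes the indicator function of any smooth convex body. Case (ii) includes the $C_c^\infty$ potentials $1_{\{q<1\}}e^{-1/(1-q)}$, where $q$ is a positive definite quadratic form. In both cases $W$ may change sign inside $\Omega$.

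**Theorem 3.** *Let $d\equiv3\pmod4$.*

*(a) Every strictly star-shaped obstacle satisfies $\liminf_{r\to\infty} n_{\mathcal O}(r)/r^d>0$.*

*(b) For an arbitrary obstacle $\mathcal O$, the same holds for $\{x:\operatorname{dist}(x,\mathcal O)<t\}$, for all small $t>0$ outside a set of Hausdorff dimension zero.*

We do not prove the lower bound for every potential or every obstacle. In particular, we do not know whether $Z=\{0\}$ is always possible in Theorem 1.

### Method

Bulger and Pushnitski [BP], following Birman and Yafaev, treat the high-energy Born approximation as a semiclassical pseudodifferential operator. They obtain its eigenvalue density from the traces of its powers, and pass to rough potentials by Schatten bounds. For real $V$ the even moments of the symbol are positive, so there are many eigenvalues of the natural size, whatever the sign of $V$.

We use this idea at imaginary $k$ in §3 and at real $k$ in §4. The logarithm of the product of these eigenvalues is subharmonic in $k$, and it is much smaller in another part of the plane. The maximum principle then forces exponential growth somewhere. This produces resonances on average over the coupling. In §5 we pass to individual couplings, using plurisubharmonicity as first done for resonances in [C1].

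Theorems 2 and 3 combine the monotonicity of Lax and Phillips [LP] with an eigenvalue-variation argument in the spirit of Wegner's estimate.

## 2. Preliminaries

Put $\kappa=\frac12(2\pi)^{1-d}$ and $\epsilon=(-1)^{(d+1)/2}$. Let $Jf(\omega)=f(-\omega)$ on $L^2(\mathbb S^{d-1})$. We write $s_j$ for singular values and $\|\cdot\|_p$ for Schatten norms. Eigenvalues are listed by decreasing modulus, with algebraic multiplicity. Fix a radial cutoff $0\le\chi\le1$ equal to $1$ on a large ball containing the scatterers. Set
$$u_0(x)=\int_{\mathbb S^{d-1}}e^{ikx\cdot\omega}f(\omega)\,d\omega,\qquad E(k)f=\chi u_0,\qquad E_\tau=E(i\tau).$$
Then $E(-k)=E(k)J$.

Let $R_0(k)=(-\Delta-k^2)^{-1}$. The family $\chi R_0(k)\chi$ is entire, and by [DZ, §3.1],
$$\|\chi R_0(k)\chi\|_{L^2\to H^j}\le C(1+|k|)^{j-1}\qquad(\operatorname{Im}k\ge0,\ j=0,1,2),\tag{2.1}$$
$$\chi\big(R_0(k)-R_0(-k)\big)\chi=i\kappa k^{d-2}E(k)E(-k)^t,\tag{2.2}$$
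where $t$ denotes the transpose. In particular,
$$\chi R_0(-i\tau)\chi=\chi R_0(i\tau)\chi+\epsilon\kappa\tau^{d-2}E_\tau JE_\tau^*\qquad(\tau>0).\tag{2.3}$$
Polynomials of degree at most $n$ span a space of dimension $O(n^{d-1})$ on the sphere. Taylor expansion of $e^{ikx\cdot\omega}$ therefore gives the standard bound
$$s_j\big(E(k):L^2\to H^1\big)\le\exp\big(C(1+|k|)-j^{1/(d-1)}/C\big).\tag{2.4}$$

The total field with incident wave $u_0$ is $u=u_0-R_0(k)\sigma_f$. For a potential, $\sigma_f=Vu$. For an obstacle, $\sigma_f=(\partial_\nu u)\delta_{\partial\mathcal O}$, with the derivative taken from outside, and $u=0$ in $\mathcal O$. The scattering matrix is
$$S(k)f=f-i\kappa k^{d-2}E(-k)^t\sigma_f.\tag{2.5}$$
We use the following known facts about $s(k)=\det S(k)$, for real potentials and for obstacles.

* **(S1)** $s$ is meromorphic, $|s|=1$ on $\mathbb R$, and $s$ has finitely many poles in $\operatorname{Im}k>0$. With finitely many exceptions, the resonances are the negatives of its zeros in $\operatorname{Im}k>0$, with multiplicity [DZ, Z3].
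* **(S2)** $\log|s(k)|\le C|k|^d$ for $\operatorname{Im}k\ge0$ and $|k|$ large [Z3, PZ, St2].
* **(S3)** The continuous argument satisfies $\arg s(k)=-\gamma k^d+o(|k|^d)$ as $k\to\pm\infty$. For potentials $\gamma=0$ [C1, Lemma 3.1]. For obstacles $\gamma=(2\pi)^{1-d}\operatorname{vol}(B(0,1))\operatorname{vol}(\mathcal O)>0$ [M2].

## 3. Growth of the eigenvalues of the Born operator

In §§3–5, $V$ is as in Theorem 1. Let $K(k)=VR_0(k)\chi$ be the operator generating the Born series, and let $\mu_j(k)$ be its eigenvalues. By (2.1), (2.2) and (2.4),
$$s_j(K(k))\le Crj^{-2/d}+\exp\big(Cr-j^{1/(d-1)}/C\big)\qquad(|k|\le r,\ r\ge1).\tag{3.1}$$
So the regularized determinant $D(z,k)=\det_d(I+zK(k))$ (see [Si]) is entire on $\mathbb C^2$. Define
$$M(z,r)=\frac1{2\pi}\int_0^{2\pi}\log|D(z,re^{i\theta})|\,d\theta .$$

For real $g$, the function $D(g,\cdot)$ has finitely many zeros in $\operatorname{Im}k\ge0$, by (2.1). By (2.2) and (2.5), the Fredholm determinant of $(I+gK(k))^{-1}(I+gK(-k))$ is the scattering determinant of $gV$. Thus, with finitely many exceptions, the zeros of $D(g,\cdot)$ are the resonances, with multiplicity. Jensen's formula gives
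$$M(g,r)=N_{gV}(r)+O_g(\log r).\tag{3.2}$$

Jensen's formula in $z$ shows that
$$G(k):=\sum_j\log^+|\mu_j(k)|=\frac1{2\pi}\int_0^{2\pi}\log|D(e^{i\varphi},k)|\,d\varphi .$$
Hence $G$ is nonnegative and subharmonic. Let $\Gamma(r)$ be its mean over $|k|=r$. Fubini's theorem and the Poisson inequality give
$$\Gamma(r)=\frac1{2\pi}\int_0^{2\pi}M(e^{i\varphi},r)\,d\varphi,\qquad \Gamma(r)\ge\tfrac13\max_{|k|\le r/2}G(k).\tag{3.3}$$

We will also use the following fact. If $T(k)$ is a holomorphic family of compact operators with eigenvalues $\lambda_j(k)$, then
$$\sum_{j\le m}\log|\lambda_j(k)|\ \text{ is subharmonic, or identically }-\infty.\tag{3.4}$$
Indeed, this sum is the logarithm of the spectral radius of the exterior power $\Lambda^mT(k)$, so Vesentini's theorem applies [R, §6.4].

**Lemma 3.1.** *There are $a,b>0$ such that, for all large $\tau$, at least $b\tau^d$ eigenvalues of $K(i\tau)$ have modulus at least $a\tau^{-2}$.*

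*Proof.* This is a weak form of the classical Weyl law. We prove it by the moment method of [BP]. The self-adjoint operator
$$B_\tau=\tau^2R_0(i\tau)^{1/2}VR_0(i\tau)^{1/2}$$
has the same nonzero eigenvalues as $\tau^2K(i\tau)$, and $\|B_\tau\|\le\|V\|_\infty$. For $V\in C_c^\infty$ it is a semiclassical pseudodifferential operator with parameter $1/\tau$ and principal symbol $V(x)/(1+|\xi|^2)$. So for integers $p>d/2$,
$$\lim_{\tau\to\infty}\tau^{-d}\operatorname{Tr}B_\tau^p=(2\pi)^{-d}\int V^p\,dx\int(1+|\xi|^2)^{-p}\,d\xi .\tag{3.5}$$
The Kato–Seiler–Simon inequality [Si, Theorem 4.1], applied to $|V|^{1/2}\tau R_0(i\tau)^{1/2}$, gives $\|B_\tau\|_p\le C\tau^{d/p}\|V\|_{L^p}$. Since $B_\tau$ is linear in $V$, (3.5) extends by approximation to $V\in L^\infty_c$.

The exponents $d-1$ and $d+1$ are even and exceed $d/2$. If $n$ eigenvalues of $B_\tau$ have modulus at least $a$, then
$$c\tau^d\le\operatorname{Tr}B_\tau^{d+1}\le a^2\operatorname{Tr}B_\tau^{d-1}+\|V\|_\infty^{d+1}n\le Ca^2\tau^d+\|V\|_\infty^{d+1}n.$$
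Take $a$ small. ∎

**Proposition 3.2.** *For all large $r$, $\Gamma(r)\ge cr^d(\log r)^{1-d}$.*

*Proof.* Put
$$L=(e\|V\|_\infty/a)^{1/2}>1,\qquad \tau=\frac r{32L\log r},\qquad m=\lceil b\tau^d\rceil .$$
By (3.4), the function
$$v(k)=\Big(\sum_{j\le m}\log|\mu_j(k)|+m\log\frac{e\tau^2}a\Big)^+$$
is subharmonic. Lemma 3.1 gives $v(i\tau)\ge m$.

We have $\big||\xi|^2-k^2\big|\ge(\operatorname{Im}k)^2$ for all real $\xi$. So for $\operatorname{Im}k\ge L\tau$ we get $\|K(k)\|\le a/(e\tau^2)$, and hence $v(k)=0$.

Consider the half-disc $\{|k-iL\tau|<r/4,\ \operatorname{Im}k<L\tau\}$, which lies in $\{|k|\le r/2\}$. The function $v$ vanishes on its diameter. The harmonic measure of its arc, seen from $i\tau$, is
$$\frac4\pi\arctan\frac{4(L-1)\tau}{r}\le\frac{8L\tau}r=\frac1{4\log r}.$$
Therefore $v(k)\ge4m\log r$ at some point $k$ of the arc. At that point, for large $r$,
$$G(k)\ge\sum_{j\le m}\log|\mu_j(k)|\ge4m\log r-m\log\frac{e\tau^2}a\ge m\log r .$$
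Now apply (3.3). ∎

## 4. Removing the logarithm with the X-ray transform

**Proposition 4.1.** *If $V$ has one sign or is even, then $\Gamma(r)\ge cr^d$ for all large $r$.*

*Proof.* Consider the entire family
$$Q(k)=-\kappa k^{d-1}E(-k)^tVE(k).$$
It is self-adjoint for real $k$, and satisfies
$$Q(-k)=JQ(k)J,\qquad Q(i\tau)=\epsilon\kappa\tau^{d-1}JE_\tau^*VE_\tau .$$
If $V$ has one sign, let $\Pi=I$. Otherwise $V$ is even, and we let $\Pi=(I+\epsilon J)/2$. In both cases $\Pi$ commutes with $Q(k)$. Let $\lambda_j(k)$ be the eigenvalues of $\Pi Q(k)$.

*Step 1: real $k$.* For $k>0$, $Q(k)$ is $k$ times the imaginary part of the Born approximation to $S(k)$. For $V\in C_c^\infty$, [BP, Lemma 3.1] gives
$$\lim_{k\to\infty}k^{1-d}\operatorname{Tr}Q(k)^2=(2\pi)^{1-d}\int_{\mathbb S^{d-1}}\int_{\omega^\perp}X(\omega,\eta)^2\,d\eta\,d\omega,\tag{4.1}$$
where $X(\omega,\eta)=-\frac12\int V(\eta+t\omega)\,dt$. For such $V$ the kernel of $Q(k)$ is $O(k^{-\infty})$ away from the diagonal, so also
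$$\lim_{k\to\infty}k^{1-d}\operatorname{Tr}JQ(k)^2=0.\tag{4.2}$$

The decay of the Fourier transform of surface measure gives
$$\|Q(k)\|_2^2\le Ck^{d-1}\iint\frac{|V(x)V(y)|}{|x-y|^{d-1}}\,dx\,dy\le Ck^{d-1}\|V\|_{L^2}^2$$
for $V$ supported in a fixed ball. For such $V$ we also have $\|X\|_{L^2}\le C\|V\|_{L^2}$. So (4.1) and (4.2) extend to $V\in L_c^\infty$. The limit (4.1) is positive because the X-ray transform is injective. Hence $\sum_j\lambda_j(k)^2\ge ck^{d-1}$ for large $k$.

For real $k$, (2.1) and (2.2) give $|k|^{d-1}\|E(k)\|^2\le C$, so $\|Q(k)\|\le C$. Also $\|E(k)\|_2\le C$, so $\|Q(k)\|_1\le C|k|^{d-1}$. Arguing as in Lemma 3.1, we find $a_1,b_1>0$ such that at least $b_1k^{d-1}$ of the $\lambda_j(k)$ have modulus at least $a_1$, for all large $k$.

*Step 2: imaginary $k$.* For large $r$, put $m=\lceil b_1r^{d-1}\rceil$ and
$$v(k)=\frac1{mr}\sum_{j\le m}\log|\lambda_j(rk)| .$$
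This function is even and subharmonic. It has the following properties, with constants independent of $r$.

1. $v(1)\ge-C/r$, by Step 1.
2. $v(k)\le C/r+C|\operatorname{Im}k|$, because $Q$ has exponential type and is bounded on $\mathbb R$.
3. $v(k)\le-c_1$ for $|k|\le\delta$, for some $c_1>0$ and $0<\delta<1$. Indeed, (2.4) and Weyl's inequality give $mr\,v(k)\le Cm(1+\delta r)-cm^{d/(d-1)}$ there.

Let $L>3$ and $h=\max_{0\le t\le L}v(it)^+$. Apply the maximum principle in each quadrant of the disc $|k|<L$. The arc has harmonic measure $O(L^{-2})$ from points with $|k|\le3$. So
$$v(k)\le h+C/r+C/L\qquad(|k|\le3).$$
The area mean inequality on the disc $|k-1|\le2$, together with properties 1 and 3, gives
$$-C/r\le h+C/r+C/L-c_1\delta^2/4 .$$
Fix $L$ large. Then $h\ge c>0$ for all large $r$. Thus there is $\tau\in[\delta r,Lr]$ with
$$\sum_{j\le m}\log|\lambda_j(i\tau)|\ge cmr.\tag{4.3}$$

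*Step 3: comparison with $K(-i\tau)$.* We claim that
$$|\mu_j(-i\tau)|\ge\tau^{-1}|\lambda_j(i\tau)|-1.\tag{4.4}$$

Suppose that $V$ has one sign; we may assume $V\ge0$. By (2.3), $K(-i\tau)$ has the same nonzero eigenvalues as
$$V^{1/2}R_0(i\tau)V^{1/2}+\epsilon\kappa\tau^{d-2}V^{1/2}E_\tau JE_\tau^*V^{1/2}.$$
Both terms are self-adjoint. The first has norm at most $1$ for large $\tau$. The second has the same nonzero eigenvalues as $Q(i\tau)/\tau$. This proves (4.4).

Suppose instead that $V$ is even, and restrict to functions with $w(-x)=\epsilon w(x)$. On this subspace (2.3) reads $\chi R_0(-i\tau)\chi=YY^*$, where $Y$ is the row operator
$$Y=\big(\chi R_0(i\tau)^{1/2},\ (\kappa\tau^{d-2})^{1/2}E_\tau\Pi\big).$$
The restriction of $K(-i\tau)$ therefore has the same nonzero eigenvalues as the self-adjoint operator $Y^*VY$. The second diagonal block of $Y^*VY$ is $\Pi Q(i\tau)/\tau$. Compression does not increase singular values, so (4.4) follows.

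By (4.3) and (4.4), $G(-i\tau)\ge cmr-m\log(2\tau)\ge c'r^d$. By (3.3), $\Gamma(2Lr)\ge c'r^d/3$. ∎

## 5. Proof of Theorem 1

**Lemma 5.1.** *There is $C_0$ such that $M(z,T)<C_0T^d$ whenever $T\ge1$ and $|z|\le T$.*

*Proof.* Since $d$ is odd,
$$\prod_{\zeta^d=1}D(\zeta z,k)=\prod_j\big(1+z^d\mu_j(k)^d\big).$$
Let $|z|\le2T$ and $|k|\le T$. By Weyl's inequality and (3.1), the logarithm of the modulus of this product is at most
$$\sum_j\log\big(1+CT^{2d}j^{-2}\big)+\sum_j\log\big(1+e^{CT-j^{1/(d-1)}/C}\big)\le CT^d .$$
Average over $|k|=T$ and use $M(\zeta z,T)\ge\log|D(\zeta z,0)|$ for $\zeta\ne1$. This gives
$$M(z,T)\le CT^d-\log|F(z)|,\qquad F(z)=\prod_{\zeta^d=1,\ \zeta\ne1}D(\zeta z,0).$$
We have $F(0)=1$ and $\log|F(z)|\le C|z|^d$. By Jensen's formula, the mean of $\log^-|F|$ over $|z|=2T$ is $O(T^d)$. So the mean of the subharmonic function $M(\cdot,T)^+$ over that circle is $O(T^d)$. The Poisson inequality finishes the proof. ∎

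**Proposition 5.2.** *Let $\beta\ge0$, and suppose that $\Gamma(r)\ge cr^d(\log r)^{-\beta}$ for all large $r$. Then there are $c'>0$ and $Z\subset\mathbb C$ of Hausdorff dimension zero such that*
$$M(z,r)\ge c'r^d(\log r)^{-\beta}\qquad(z\notin Z,\ r\ge r_0(z)).$$

*Proof.* We use Lelong's device of inverting a plurisubharmonic growth function; see [LG]. The function $(z,w)\mapsto M(z,|w|)$ is plurisubharmonic on $\mathbb C^2$ and nondecreasing in $|w|$. For large $T$, the set
$$\{(z,w):|z|<T,\ M(z,|w|)<C_0T^d\}$$
is therefore a pseudoconvex Hartogs domain $\{|z|<T,\ |w|<R(z)\}$. Lemma 5.1 gives $T\le R(z)\le\infty$. By pseudoconvexity, $U(z)=\log(R(z)/T)\ge0$ is superharmonic in $|z|<T$, unless it is identically $+\infty$.

Put $r_T=C_1T(\log T)^{\beta/d}$, with $C_1\ge1$ so large that $\Gamma(r_T)\ge C_0T^d$ for all large $T$. By (3.3) there is $z_T$ with $|z_T|=1$ and $R(z_T)\le r_T$. Thus
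$$U(z_T)\le B:=\log(r_T/T)=O(\log\log T).$$

Use the coordinate $\zeta=z-z_T$ on the disc $|\zeta|<\rho=T/2$. By the Riesz decomposition, $U$ is the sum of a nonnegative harmonic function and the Green potential of a positive measure. The Green function is
$$\mathcal G(\zeta,\eta)=\log\frac{|\rho^2-\zeta\bar\eta|}{\rho|\zeta-\eta|}.$$
Let $\nu_T$ be the part of the measure in $|\eta|\le\sqrt\rho$. Evaluating at $\zeta=0$ shows that its mass satisfies $|\nu_T|\le2B/\log\rho$.

The function $U-\int\mathcal G\,d\nu_T$ is nonnegative and harmonic in $|\zeta|<\sqrt\rho$. By Harnack's inequality, on $|\zeta|\le\rho^{1/4}$ it exceeds its value at $0$ by at most $CB\rho^{-1/4}$. Also
$$\mathcal G(\zeta,\eta)-\mathcal G(0,\eta)\le\log2+\log\Big(1+\frac{|\zeta|}{|\zeta-\eta|}\Big).$$
So for large $T$ and $|\zeta|\le\rho^{1/4}$,
$$U(z)\le B+1+P_T(z),\qquad P_T(z)=\int\log\Big(1+\frac{|\zeta|}{|\zeta-\eta|}\Big)d\nu_T(\eta).\tag{5.1}$$

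Let $Z$ be the Borel set of $z$ such that $P_T(z)>1$ for infinitely many $T=2^j$. Suppose that $Z$ has positive dimension. By Frostman's lemma it carries a compactly supported probability measure $\mathfrak m$ with $\mathfrak m(B(z,t))\le Ct^\alpha$ for some $\alpha>0$. Then $\int(1+|\zeta|/|\zeta-\eta|)^{\alpha/2}d\mathfrak m(z)$ is bounded uniformly in $\eta$ and $T$. If $\nu_T\neq0$, Jensen's inequality gives
$$\int\exp\Big(\frac{\alpha P_T}{2|\nu_T|}\Big)d\mathfrak m\le C .$$
Hence $\mathfrak m\{P_{2^j}>1\}\le Ce^{-cj/\log j}$. The Borel–Cantelli lemma gives $\mathfrak m(Z)=0$, a contradiction. So $Z$ has dimension zero.

For $z\notin Z$ and all large $T=2^j$, (5.1) gives $R(z)\le e^2r_T$. That is, $M(z,e^2r_T)\ge C_0T^d$. The proposition follows from the monotonicity of $M(z,\cdot)$. ∎

*Proof of Theorem 1.* Apply Proposition 5.2 and (3.2). We may take $\beta=d-1$ by Proposition 3.2, and $\beta=0$ in case (b) by Proposition 4.1. This gives $N_{gV}(r)\ge cr^d(\log r)^{-\beta}$. By Lemma 5.1, for $0<\delta<1$ and $\delta r$ large,
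$$N_{gV}(r)\le2C_0(\delta r)^d+n_{gV}(r)\log(1/\delta).$$
Take $\delta=1/\log r$ in case (a), and a small constant $\delta$ in case (b). ∎

## 6. Two lemmas on the scattering determinant

**Lemma 6.1.** *Consider a real potential or an obstacle. Suppose that its counting function satisfies $n(r)=o(r^d)$ along a sequence $r\to\infty$. Then, along that sequence,*
$$\log|s(i\tau)|\le\gamma\operatorname{Im}\big((i\tau)^d\big)+o(r^d)\qquad\text{uniformly for } r/4\le\tau\le r/2.$$

*Proof.* After multiplying $s$ by a fixed finite Blaschke product, we may assume that it has no poles in the upper half-plane. Let $b_r(k)=\prod(k-k_j)/(k-\bar k_j)$, the product being over the zeros of $s$ with $\operatorname{Im}k_j>0$ and $|k_j|<r$. By (S1) there are $o(r^d)$ factors. By reflection, $s/b_r$ has no zeros or poles in $|k|<r$. Write
$$\frac{s(rk)}{b_r(rk)}=e^{i\theta_r}\exp\big(r^dh_r(k)\big)\qquad(|k|<1),$$
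with $\theta_r$ real and $h_r(0)=0$.

The argument of each Blaschke factor varies by at most $2\pi$ on $\mathbb R$. So (S3) gives
$$h_r(x)\to-i\gamma x^d\qquad(-1<x<1).\tag{6.1}$$

The harmonic function $v_r=\operatorname{Re}h_r$ vanishes on $(-1,1)$. In the upper half-disc, (S2) gives
$$r^{-d}\log|s(rk)|\le v_r(k)\le C+r^{-d}\log\frac1{|b_r(rk)|}.\tag{6.2}$$
The area integral of the last term is $o(1)$. The function $v_r^+1_{\{\operatorname{Im}k>0\}}$ is subharmonic in the unit disc, and is thus bounded in $L^1$. It follows that $v_r\le C$ on the upper half of the circle $|k|=3/4$.

By the Poisson formula for the half-disc,
$$\int_{-1/2}^{1/2}\partial_yv_r(x)\,dx=\int_0^\pi v_r(\tfrac34e^{i\theta})\,p(\theta)\,d\theta,\qquad p(\theta)\asymp\sin\theta .$$
The left side is bounded, by (6.1) and the Cauchy–Riemann equations. Since $v_r\le C$ on the arc, $\int_0^\pi|v_r(\frac34e^{i\theta})|\sin\theta\,d\theta$ is bounded. The Poisson formula now shows that $v_r$, and hence $h_r$, is locally uniformly bounded in $|k|<3/4$.

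By (6.1) and Vitali's theorem, $h_r(k)\to-i\gamma k^d$ locally uniformly there. The first inequality in (6.2) completes the proof. ∎

For a trace class operator $A\ge0$ on $L^2(\mathbb S^{d-1})$, let $\lambda_j^\pm(A)$ be the positive eigenvalues of $\pm A^{1/2}JA^{1/2}$, in decreasing order and padded with zeros. The nonzero eigenvalues of $JA$ are the nonzero numbers $\pm\lambda_j^\pm(A)$, and $\lambda_j^\pm(A)\le s_j(A)$.

If $0\le A_1\le A_2$, then $A_1^{1/2}=YA_2^{1/2}$ for a contraction $Y$. So $A_1^{1/2}JA_1^{1/2}=YA_2^{1/2}JA_2^{1/2}Y^*$, and the min–max principle gives
$$\lambda_j^\pm(A_1)\le\lambda_j^\pm(A_2).\tag{6.3}$$
Put $\Phi(A)=\sum_{j,\pm}\log^+\lambda_j^\pm(A)\ge0$.

**Lemma 6.2.** *Let $A(t,\tau)\ge0$ be given for $t$ in a compact interval and all large $\tau$. Suppose that, with constants $C,c_0>0$ independent of $t$ and $\tau$,*
$$s_j(A(t,\tau))\le e^{C\tau-j^{1/(d-1)}/C},\qquad t\mapsto e^{-c_0t}A(t,\tau)\ \text{is nondecreasing}.\tag{6.4}$$
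*Then for each $t$ outside a set of Hausdorff dimension zero, for both signs and all sufficiently large integers $\tau$,*
$$\log|\det(I\pm JA(t,\tau))|\ge\Phi(A(t,\tau))-C\tau^{d-1/2}.$$

*Proof.* For $\lambda>0$ we have
$$\log|1\pm\lambda|\ge\log^+\lambda-\psi(\lambda),\qquad\psi(\lambda)=-\log\big(1-e^{-|\log\lambda|}\big).$$
Set $\psi(0)=0$. If $C_2$ is large, the indices $j>C_2\tau^{d-1}$ contribute $O(1)$ to $\sum\psi(\lambda_j^\pm)$.

By (6.3), each function $e^{-c_0t}\lambda_j^\pm(A(t,\tau))$ is nondecreasing in $t$. So the set where $|\log\lambda_j^\pm|<e^{-\sqrt\tau}$ lies in an interval of length $2e^{-\sqrt\tau}/c_0$. Outside $O(\tau^{d-1})$ such intervals we have $\psi(\lambda_j^\pm)\le\sqrt\tau+1$ for all $j\le C_2\tau^{d-1}$, and the desired inequality holds.

Finally, $\sum_{\tau\in\mathbb N}\tau^{d-1}e^{-\alpha\sqrt\tau}<\infty$ for every $\alpha>0$. So the set of $t$ excluded for infinitely many integers $\tau$ has dimension zero. ∎

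## 7. Proofs of Theorems 2 and 3

At $k=i\tau$ with $\tau$ large, (2.5) becomes
$$S(i\tau)=I+\epsilon JA,\qquad Af=\kappa\tau^{d-2}E_\tau^*\sigma_f .$$
The operator $A$ is real and symmetric, so it suffices to test it on real $f$. For such $f$,
$$\langle Af,f\rangle=\kappa\tau^{d-2}\int u_0\,\sigma_f .\tag{7.1}$$
Consider two scatterers with the same incident wave, with sources $\sigma_1,\sigma_2$ and total fields $u_1,u_2$. The symmetry of $R_0(i\tau)$ gives
$$\langle(A_2-A_1)f,f\rangle=\kappa\tau^{d-2}\int(u_1\sigma_2-u_2\sigma_1).\tag{7.2}$$

### Proof of Theorem 3

Let $\mathcal O_t$, with $t$ in a compact interval, be a smooth family of obstacles whose outward normal velocity $v$ is strictly positive. Let $A(t,\tau)$ be the corresponding operators. We verify (6.4).

The function $w=R_0(i\tau)\sigma_f$ equals $u_0$ on $\mathcal O_t$ and solves $(-\Delta+\tau^2)w=0$ outside. So it minimizes
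$$\mathcal E(w)=\int_{\mathbb R^d}\big(|\nabla w|^2+\tau^2w^2\big)$$
among $H^1$ functions equal to $u_0$ on $\mathcal O_t$. Moreover,
$$\mathcal E(w)=\int_{\partial\mathcal O_t}w\,\partial_\nu u,\qquad\langle Af,f\rangle=\kappa\tau^{d-2}\mathcal E(w).$$
Thus $0\le\langle Af,f\rangle\le\kappa\tau^d\|E_\tau f\|_{H^1}^2$ for $\tau\ge1$. With (2.4), this gives the first condition in (6.4).

The trace theorem gives $\|w\|_{L^2(\partial\mathcal O_t)}^2\le C\mathcal E(w)$. By Cauchy–Schwarz,
$$\mathcal E(w)\le C\|\partial_\nu u\|_{L^2(\partial\mathcal O_t)}^2,$$
uniformly in $t$ and $\tau\ge1$.

For $t'>t$, the integral in (7.2) equals $\int_{\partial\mathcal O_{t'}}u_t\,\partial_\nu u_{t'}$. The solution of the Dirichlet problem depends smoothly on the domain. Dividing by $t'-t$ and passing to the limit gives Hadamard's formula, and hence
$$\partial_t\langle Af,f\rangle=\kappa\tau^{d-2}\int_{\partial\mathcal O_t}v\,(\partial_\nu u)^2\ge c_0\langle Af,f\rangle .$$
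This is the second condition in (6.4).

By Lemma 6.2, for $t$ outside a set of dimension zero, the scattering determinant of $\mathcal O_t$ satisfies
$$\log|s(i\tau)|\ge-C\tau^{d-1/2}$$
for all large integers $\tau$. For $d\equiv3\pmod4$ we have $\gamma\operatorname{Im}((i\tau)^d)=-\gamma\tau^d$, with $\gamma>0$. Lemma 6.1 therefore rules out $\liminf n_{\mathcal O_t}(r)/r^d=0$.

The parallel bodies of $\mathcal O$ form such a family for small $t$, with $v=1$. This proves (b). If $\mathcal O$ is strictly star-shaped, its dilates $t\mathcal O$, $1\le t\le2$, also form such a family. Since $n_{t\mathcal O}(r)=n_{\mathcal O}(tr)$, a single good value of $t$ proves (a). ∎

### Proof of Theorem 2

Fix $g\ne0$. Let $V_t(x)=gt^{-2}V(x/t)$, $1\le t\le2$, with corresponding operators $A(t,\tau)$. Scaling gives
$$A(t,\tau)=A(1,t\tau),\qquad n_{V_t}(r)=n_{gV}(tr).$$
We verify (6.4) for $\widetilde A=(\operatorname{sgn}g)A$. The singular value bound follows from (2.4), since $\|V_tR_0(i\tau)\|=O(\tau^{-2})$. By scaling, it remains to prove that
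$$\widetilde A\ge0,\qquad\partial_t\langle\widetilde Af,f\rangle\ge c\langle\widetilde Af,f\rangle\qquad\text{at }t=1,\text{ for all large }\tau.\tag{7.3}$$

*Step 1: concentration near the boundary.* Let $u$ be the total field at $t=1$, and put $H=\int|V|u^2$. Since $\Delta u=(\tau^2+gV)u$, we have
$$\Delta(u^2)\ge\tau^2u^2\tag{7.4}$$
for large $\tau$.

Choose a compact set $F\subset\Omega$, containing a ball $B(0,a)$, such that $W>0$ on $\Omega\setminus F$. In case (ii), require also that $x\cdot\nabla W\le-3W$ there. Test (7.4) against a nonnegative $\varphi\in C_c^\infty(\Omega)$ equal to $1$ near $F$. Since $W$ is bounded below by a positive constant on $\operatorname{supp}\Delta\varphi$,
$$\int_Fu^2\le C\tau^{-2}H.\tag{7.5}$$
Hence $\int Vu^2=(1+O(\tau^{-2}))H$. Substituting $u_0=u+gR_0(i\tau)Vu$ in (7.1) gives
$$\langle\widetilde Af,f\rangle=\kappa|g|\tau^{d-2}\big(1+O(\tau^{-2})\big)H.\tag{7.6}$$
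In particular, $\widetilde A\ge0$.

*Step 2: the derivative.* The integral in (7.2) is now $\int(V_t-V_1)u_tu_1$. The map $t\mapsto V_t$ is continuous in $L^p$ for $p<\infty$. So $u_t\to u_1$ locally uniformly, by the equation $u_t=u_0-R_0(i\tau)V_tu_t$. Since $V$ has bounded variation, the difference quotients of $V_t$ are bounded in $L^1$ and converge weakly as measures. Therefore
$$\partial_t\langle\widetilde Af,f\rangle\big|_{t=1}=\kappa|g|\tau^{d-2}\,\mathcal I,\qquad
\mathcal I=\int_{\partial\Omega}(x\cdot\nu)Wu^2-\int_\Omega(2W+x\cdot\nabla W)u^2 .$$

In case (ii), (7.5) gives, for large $\tau$,
$$\mathcal I\ge\int_{\Omega\setminus F}Wu^2-C\int_Fu^2\ge H/2.$$

In case (i), let $\rho$ be a smooth defining function of $\Omega$, positive inside, and put $\varphi=1-e^{-\tau\rho}$. For large $\tau$,
$$(\tau^2-\Delta)\varphi=\tau^2(1-e^{-\tau\rho})+\big(\tau^2|\nabla\rho|^2-\tau\Delta\rho\big)e^{-\tau\rho}\ge c\tau^2\quad\text{in }\Omega.$$
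Green's formula and (7.4) give
$$c\tau^2\int_\Omega u^2\le-\int_{\partial\Omega}u^2\,\partial_\nu\varphi\le C\tau\int_{\partial\Omega}u^2 .$$
Thus $\mathcal I\ge(c\tau-C)\int_\Omega u^2\ge H/2$ for large $\tau$.

In both cases, comparison with (7.6) proves (7.3).

*Step 3: large eigenvalues.* The estimate (7.5) also holds with $u_0$ in place of $u$ on both sides. Moreover, $\int|V|u_0^2=(1+O(\tau^{-2}))H$. So (7.6) gives
$$\widetilde A(1,\tau)\ge A_0:=c\,E_\tau^*1_{B(0,a)}E_\tau .$$
The operator $A_0$ commutes with $J$. On spherical harmonics of degree $\ell$ it acts as multiplication by
$$c\,(2\pi)^d\tau^{2-d}\int_0^aI_q(\tau y)^2\,y\,dy,\qquad q=\ell+\tfrac d2-1,$$
where $I_q$ is the modified Bessel function.

Put $\delta=a/(8e)$. For large $\tau$, $\delta\tau\le q\le2\delta\tau$ and $y\ge a/2$,
$$I_q(\tau y)\ge\frac{(\tau y/2)^q}{q^q}\ge e^q .$$
Here we kept the first term of the power series and bounded its denominator by $q^q$. So at least $c\tau^{d-1}$ eigenvalues of $A_0$ exceed $e^{c\tau}$. By (6.3) and scaling, $\Phi(\widetilde A(t,\tau))\ge c\tau^d$ for $1\le t\le2$.

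By Lemma 6.2 there is $t\in[1,2]$ for which the scattering determinant of $V_t$ satisfies $\log|s(i\tau)|\ge c\tau^d$ for all large integers $\tau$. Since $\gamma=0$ for potentials, Lemma 6.1 gives $\liminf n_{V_t}(r)/r^d>0$. By scaling, the same holds for $gV$. ∎
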